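\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sh}{\mathsf t}
\newcommand{\run}[1]{\bigskip\noindent{\bf #1}.}

\begin{document}

\begin{center}
{\Large\bf Heat Equation for a Class of Deterministic Lattices\\[2pt]
without Separation of Time Scales}
\end{center}
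\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{abstract}
We derive the heat equation for the energy of a lattice of pinned harmonic oscillators, in any dimension, when each oscillator feels a magnetic field generated by an expanding map. The model is due to Canestrari, Liverani and Olla, who treated the regime where the map is iterated faster and faster as the system grows. Here no parameter of the dynamics is rescaled or assumed to be small. The field is any non-constant $C^1$ function of the chaotic variable, and no local equilibrium is assumed at time zero. We also prove a Devroye inequality, uniform in time. It shows that the energy profile itself, and not only its mean, follows the heat equation.
\end{abstract}

\section{Introduction}

The subject of this paper is the transport of energy in an infinite lattice of harmonic oscillators, each of which is placed in a magnetic field generated by an expanding map. The equations of motion are Newton's equations. They conserve energy and contain no noise. Without the field, energy travels ballistically. We show that with the field it obeys the heat equation.

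Deriving the heat equation from mechanics is an old problem, see \cite{BLR}. For lattices of oscillators, most results rely on a conservative noise, as in \cite{BO,Be}. For deterministic lattices, Dolgopyat and Liverani \cite{DL} obtained a stochastic exchange of energy in a weak coupling limit, and Bricmont and Kupiainen \cite{BK} proved diffusion for certain weakly coupled non-Hamiltonian maps. The work closest to ours is that of Canestrari, Liverani and Olla \cite{CLO}, who introduced the present model in dimension one and derived the heat equation for the averaged energy. In their theorem the map is iterated every $\varepsilon$ units of time, the field has size $\varepsilon^{-1/2}$, and $\varepsilon$ tends to zero like a power of the size of the system. The oscillators therefore see a white noise in the limit. To our knowledge it has remained open whether the heat equation holds for one fixed microscopic dynamics, that is, with $\varepsilon$ independent of the size.

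In the present paper we answer this question for pinned oscillators. The result holds in every dimension, for every period of iteration and for every non-constant field, weak or strong. It holds for each sequence of initial positions and velocities that has a macroscopic energy profile. Unless a positive fraction of the energy starts on a single site, the convergence is a law of large numbers.

Our method comes from the proof of Devroye inequality by Chazottes, Collet and Schmitt \cite{CCS}, see also \cite{CMS,CG}. There, the variance of a general function of an orbit is written as a sum of squared martingale increments, one for each application of the transfer operator. Each increment is then estimated by telescoping through the past and using the spectral gap. We use this procedure twice.

The first use is to produce the gap. The transfer operator that governs the energy lives on an infinite product of expanding maps and has an infinite-dimensional fibre, so the usual compactness argument is not available. However, the martingale increments of an approximate eigenvector are small. This forces it to be almost invariant under the holonomies of the dynamics, and an argument from scattering theory shows that only the total energy has this property.

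The second use is to bound the variance of the energy profile. The inequality of \cite{CCS} cannot be applied as it stands, because it involves the sum of the squared Lipschitz constants over all times and sites. We replace these constants by commutators with the averaged state, whose squares are summable.

Some other ingredients are borrowed. The decomposition into Bloch fibres and the expansion of the leading eigenvalue follow Pillet \cite{Pi} and Kang and Schenker \cite{KS}, who studied Schr\"odinger equations with Markovian potentials. The diffusion theorem of \cite{KS} assumes an $L^2$ spectral gap for the driving process, which an expanding map does not have. The use of holonomy loops for isometric extensions goes back to Brin \cite{Br}, see also \cite{Do}. The martingale formula for the diffusion constant is in the spirit of Gordin \cite{Go}.

Several questions are not settled here. We do not treat the unpinned lattice, where long waves destroy the gap. We take the chaotic variables to be distributed according to their invariant measure. Finally, as in \cite{CLO}, the oscillators are harmonic and do not act back on the field.

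\bigskip

{\em Outline of the paper}. Sect.~\ref{setup} describes the model and Sect.~\ref{main} states the two theorems. Sect.~\ref{prep} introduces the holonomies, a scattering operator and the transfer operator. The spectral gap is proved in Sect.~\ref{gapproof} and the theorems in Sect.~\ref{proofs}.

\section{A class of chaotically driven lattices}\label{setup}

\noindent{\bf The expanding map}.
Let $f$ be a map of $[0,1]$ with finitely many, and at least two, increasing full branches. We assume that its inverse branches $h_0,h_1,\ldots$ are $C^2$ on $[0,1]$ with $0<h_a'\le\lambda<1$, and we number them so that $h_0(0)=0$. Every $C^2$ map of the circle with $f'>1$ is of this form, once the circle is cut at a fixed point. It is classical that $f$ has a unique absolutely continuous invariant probability $m$, whose density $\varphi$ is Lipschitz and bounded away from zero.

Fix $d\ge1$. We put $\Theta=[0,1]^{\Z^d}$, $\mu=m^{\otimes\Z^d}$ and $(T\theta)_x=f(\theta_x)$. Expectations and variances in the theorems refer to $\mu$.

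\run{Equations of motion}
Fix $\omega_0>0$, $\tau>0$ and a non-constant function $b\in C^1([0,1],\R)$. The oscillators $q_x\in\R^2$, $x\in\Z^d$, satisfy
\begin{equation}\label{newton}
\ddot q_x=(\Delta q)_x-\omega_0^2q_x+b\big(f^{\lfloor t/\tau\rfloor}(\theta_x)\big)\,J\dot q_x ,
\end{equation}
where $\Delta$ is the lattice Laplacian and $J$ is a rotation by a right angle. The energy at $x$ is
$$
\cE_x=\frac12|\dot q_x|^2+\frac{\omega_0^2}2|q_x|^2+\frac14\sum_{|y-x|=1}|q_y-q_x|^2 .
$$
We consider initial data with $0<\cE:=\sum_x\cE_x<\infty$. The total energy $\cE$ is conserved.

\run{Unitary form}
Identify $\R^2$ with $\C$ so that $J$ is multiplication by $-i$. Put $\omega=(\omega_0^2-\Delta)^{1/2}$ and $\psi=(\omega q,\dot q)\in\ell^2(\Z^d;\C^2)$. Then $\|\psi\|^2=2\cE$, and (\ref{newton}) reads $i\dot\psi=H(T^{\lfloor t/\tau\rfloor}\theta)\psi$, where
$$
H(\theta)=H_0+\sum_xb(\theta_x)B_x,\qquad
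H_0=\begin{pmatrix}0&i\omega\\-i\omega&0\end{pmatrix}.
$$
Here $B_x$ is the rank one projection on the vector $e_x$ which equals $e=(0,1)$ at $x$ and vanishes elsewhere. Since $\omega_0>0$, the symbol of $\omega$ is analytic and the kernel of $H_0$ decays exponentially. We write
$$
U(\theta)=e^{-i\tau H(\theta)},\qquad U_n(\theta)=U(T^{n-1}\theta)\cdots U(\theta),\qquad\psi_n=U_n(\theta)\psi .
$$

\section{Heat equation and Devroye inequality}\label{main}

For each $N\ge1$ choose initial positions and velocities, not depending on $\theta$. The rescaled energy profile is the probability measure on $\R^d$
$$
\pi^N_t=\frac1{\cE}\sum_x\cE_x(N^2t)\,\delta_{x/N}.
$$

\begin{theorem}[Heat equation]\label{heat}
There is a constant $D>0$, depending only on $d,f,b,\tau,\omega_0$, with the following property. Assume that $\pi_0^N$ converges weakly to a probability measure $\pi_0$, and let $\pi_t=e^{tD\Delta}\pi_0$ be the solution of the heat equation on $\R^d$. Then for every $t>0$ and every bounded Lipschitz function $g$,
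$$
\lim_{N\to\infty}\E\int g\,d\pi_t^N=\int g\,d\pi_t .
$$
If moreover $\max_x\cE_x(0)/\cE\to0$, which is automatic when $\pi_0$ has no atoms, then
$$
\lim_{N\to\infty}\E\Big|\int g\,d\pi^N_t-\int g\,d\pi_t\Big|^2=0 .
$$
\end{theorem}

The constant $D$ is given by (\ref{GK}) below. The second assertion comes from the next inequality, in which neither the time nor the observable is restricted.

\begin{theorem}[Devroye inequality for the lattice]\label{devroye}
There is a constant $C$ such that for every $n\ge1$, every bounded operator $A$ on $\ell^2(\Z^d;\C^2)$ and every unit vector $\psi$,
$$
\var\langle\psi_n,A\psi_n\rangle\le C\,\|A\|_\op^2\,\|\psi\|_\infty^2\,\big(1+|\log\|\psi\|_\infty|\big)^{d+4}.
$$
\end{theorem}

If the energy is initially spread evenly over $N^d$ sites, the bound is of order $N^{-d}(\log N)^{d+4}$.

The proofs use only the decay and the lattice symmetries of $H_0$, the fact that $B_x$ has rank one, and Lemma \ref{bands}. They therefore also apply to the density $|\psi(x)|^2$ for the lattice Schr\"odinger equation $i\dot\psi=-\Delta\psi+b(f^{\lfloor t/\tau\rfloor}\theta_x)\psi$.

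\section{Preparatory notions and results}\label{prep}

The constants $C,\kappa>0$ and $\gamma\in(0,1)$ may change from line to line. We often use the Efron--Stein inequality \cite{ES,St}: if $F$ is a square integrable function of countably many independent variables, with values in a Hilbert space, then
$$
\var F\le\frac12\sum_z\E\|F-F^{(z)}\|^2,
$$
where $F^{(z)}$ is obtained by resampling the variable of index $z$.

\subsection{Backward orbits}

Given $f(y')=y$, the point $y'$ equals $h_a(y)$ with probability
$$
p_a(y)=\varphi(h_ay)\,h_a'(y)/\varphi(y).
$$
These functions are Lipschitz and bounded away from zero. A {\em past} is a sequence $w=(w^1,w^2,\ldots)$ of branch indices. It determines the backward orbit $y^{-n}=h_{w^n}\circ\cdots\circ h_{w^1}(y)$. The {\em backward chain} chooses $w^n=a$ with probability $p_a(y^{-n+1})$.

Doing this independently at all sites, from a configuration $\eta$ of law $\mu$, gives a random pair $(w,\eta)$. Its law has full support in a compact product space, and each $\eta^{-n}$ has law $\mu$. We denote by $0$ both the null configuration and the null past.

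\begin{lemma}\label{chain}
{\rm(i)} The law of $(w_z,\eta_z)$ lies between $C^{-1}$ and $C$ times the product of its marginals.

{\rm(ii)} If $F$ depends only on $\eta$ and $G$ only on $w$, then $\var F\le C\,\E|F-G|^2$.

{\rm(iii)} The backward chains issued from any two points $y,y'\in[0,1]$ can be coupled step by step so that $\E|y^{-n}-y'^{-n}|^2\le C\gamma^n$.
\end{lemma}

\begin{proof}
The functions $\log p_a$ are Lipschitz and the branches contract. Hence the probabilities of a given word from two starting points have a bounded ratio, which is (i).

By (i), the maximal correlation between $w_z$ and $\eta_z$ is at most $1-C^{-1}$. The maximal correlation of a family of independent pairs is the supremum of the individual ones \cite{Wi}. This gives (ii).

For (iii), use at each step the maximal coupling of the two choices of branch, as in \cite{BFG}. After $j$ consecutive agreements the distance is at most $\lambda^j$, so the next choices disagree with probability at most $\min(1-C^{-1},C\lambda^j)$. Thus after each disagreement there is a probability bounded below that no other one occurs, and the next one occurs $j$ steps later with probability at most $C\lambda^j$. The time of the last disagreement therefore has an exponential tail.
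\end{proof}

\subsection{Propagators and holonomies}

We regard operators as matrices $A(x,y)$ with $2\times2$ blocks, and $|\cdot|$ is the Hilbert--Schmidt norm of a block. A family of matrices is {\bf short range} if $|A(x,y)|\le Ce^{-\kappa|x-y|}$, and {\bf local} if $|A(x,y)|\le Ce^{-\kappa(|x|+|y|)}$, with constants uniform in the family. Products of short range families are short range. The product of a short range family and a local one is local.

Let $\cU(t,s)$ be the propagator of $H_0+\sum_x\beta_x(t)B_x$, for any bounded real functions $\beta_x$. If $a:\Z^d\to\R$ is $\kappa$-Lipschitz with $\kappa$ small, then $\|e^aH_0e^{-a}-H_0\|_\op\le C\kappa$, and $e^a$ commutes with every $B_x$. Hence
\begin{equation}\label{cone}
\|e^a\,\cU(t,s)\,e^{-a}\|_\op\le e^{C\kappa|t-s|},\qquad
|\cU(t,s)(x,y)|\le Ce^{C\kappa|t-s|-\kappa|x-y|},
\end{equation}
with $C$ independent of $\kappa$. Taking $\kappa$ of order $(1+|t-s|)^{-1}$ and applying the Cauchy--Schwarz inequality to a row, we get
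\begin{equation}\label{sup}
\|\cU(t,s)\|_{\ell^\infty\to\ell^\infty}\le C(1+|t-s|)^{d/2}.
\end{equation}
Now put
$$
\Pi_n(w,\eta)=U(\eta^{-1})\cdots U(\eta^{-n}),\qquad V^n_w(\eta)=\Pi_n(w,\eta)\,\Pi_n(w,0)^* .
$$

\begin{lemma}\label{holo}
There are unitary operators $V_w(\eta)$ such that
$$
|(V_w(\eta)-V_w^n(\eta))(x,y)|\le C\gamma^ne^{-\kappa|x-y|}.
$$
They are short range and their entries are continuous in $(w,\eta)$. If $\eta,\eta'$ agree outside a fixed finite set, then $V_w(\eta')-V_w(\eta)$ is local. If $w,w'$ agree outside a fixed finite set and $l$ is fixed, then $\Pi_l(w',\eta)-\Pi_l(w,\eta)$ is local.
\end{lemma}

\begin{proof}
For any $\eta,\eta'$, the operator $\Pi_N(w,\eta')\Pi_N(w,\eta)^*-1$ equals
\begin{equation}\label{tele}
\sum_{n<N}\Pi_n(w,\eta')\big[U(\eta'^{-n-1})U(\eta^{-n-1})^*-1\big]\Pi_n(w,\eta)^* .
\end{equation}
By Duhamel's formula, the bracket is an integral over $[0,\tau]$ of $\sum_z\delta_zB_z$ multiplied on both sides by propagators. Here $|\delta_z|\le C\lambda^n$, and $\delta_z=0$ if $\eta_z=\eta'_z$. By (\ref{cone}), the $n$-th term of (\ref{tele}) has entries bounded by $C\lambda^ne^{C\kappa n}e^{-\kappa|x-y|}$. They are also bounded by
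$$
C\lambda^ne^{C\kappa n}\sum_{z:\,\eta_z\ne\eta_z'}e^{-\kappa|x-z|-\kappa|z-y|}.
$$
For $\kappa$ small these bounds are summable in $n$. This proves the convergence and the first locality statement. The second follows from Duhamel's formula in the same way. Finally $H(\theta)$ is strongly continuous in $\theta$, so the entries of $V_w^n(\eta)$ are continuous, and they converge uniformly.
\end{proof}

We write $V(\eta)=V_0(\eta)$ for the holonomy along the null past, and
$$
\widetilde U_l(w,\eta)=V(\eta)^*\,\Pi_l(w,\eta)\,V(\eta^{-l}).
$$
This depends only on $\eta$ and on the first $l$ letters of $w$.

Continuity will be used in the following form. Let $A(\iota)$ be a local family whose entries are continuous in a parameter $\iota$, ranging over a compact metric space. By dominated convergence,
\begin{equation}\label{unif}
\lim_{\delta\to0}\ \sum_{x,y}(1+|y|)\sup_{\operatorname{dist}(\iota,\iota')\le\delta}|A(\iota)(x,y)-A(\iota')(x,y)|=0 .
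\end{equation}
For a short range family the same holds for each fixed row $x$.

\subsection{A scattering operator}

The operators $H_*=H(0)$ and $U_*=U(0)$ are translation invariant. With the convention $\hat\zeta(p)=\sum_xe^{-ip\cdot x}\zeta(x)$, $p\in\T^d=\R^d/2\pi\Z^d$, the symbol of $H_*$ has the simple eigenvalues
$$
E_\pm(p)=\frac{b(0)}2\pm\Omega(p),\qquad
\Omega(p)^2=\omega_0^2+\frac{b(0)^2}4+2\sum_{i=1}^d(1-\cos p_i).
$$
Let $v_\pm(p)$ be corresponding unit eigenvectors.

\begin{lemma}\label{bands}
We have $\langle v_\sigma(p),e\rangle\neq0$ for all $p$ and $\sigma$. The analytic function $p\mapsto E_{\sigma'}(p+k)-E_\sigma(p)$ is constant only if $\sigma=\sigma'$ and $k=0$ in $\T^d$.
\end{lemma}

\begin{proof}
The vector $(1,0)$ is not an eigenvector, because the symbol of $\omega$ does not vanish. Suppose that $\Omega(p+k)=\pm\Omega(p)+c$ for all $p$. Squaring shows that $c\,\Omega$ is a trigonometric polynomial. But $\Omega$ is not one, since its square has degree one in $p_1$. Hence $c=0$ and the sign is $+$. As $\Omega$ attains its minimum only at $0$, we get $k=0$.
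\end{proof}

The points $h_{a_l}\circ\cdots\circ h_{a_1}(0)$ are dense and $b$ is not constant. We fix such a point $y_*$, with its length $l$, so that $b(y_*)\ne b(0)$. Let $w_*$ be the past which is $(a_1,\ldots,a_l,0,0,\ldots)$ at the origin and null at the other sites. Put
$$
S=U_*^{-l}\,\widetilde U_l(w_*,0),\qquad K=S-1 .
$$
By Lemma \ref{holo}, $S$ is unitary and $K$ is local. For a plane wave $\zeta(x)=e^{ip\cdot x}v$, let $\widehat K(p',p)v$ be the Fourier transform of $K\zeta$ at $p'$.

\begin{lemma}\label{scat}
For every $p$, every $v\in\C^2\setminus\{0\}$ and each $\sigma'$, we have
$$
\langle v_{\sigma'}(p'),\widehat K(p',p)v\rangle\ne0\quad\text{for almost every }p'.
$$
\end{lemma}

\begin{proof}
Let $(y_n)_{n\in\Z}$ be the orbit which vanishes for $n\ge l$ and whose backward part from time $l$ follows $w_*$, so that $y_0=y_*$. Put $\beta(t)=b(y_{\lfloor t/\tau\rfloor})-b(0)$. This function decays exponentially as $t\to-\infty$, vanishes for $t\ge l\tau$, and is non-zero on $[0,\tau)$. Let $\cU$ be the propagator of $H_*+\beta(t)B_0$, and let $W=\lim_n\cU(0,-n\tau)U_*^{-n}$, which is one of the operators $V(\eta)$. Then $S=U_*^{-l}\cU(l\tau,0)W$.

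For $\zeta\in\ell^2$ put $\zeta(t)=\cU(t,0)W\zeta$ and $u(t)=\beta(t)\langle e_0,\zeta(t)\rangle$. Duhamel's formula gives
\begin{equation}\label{duh}
e^{itH_*}\zeta(t)=\zeta-i\int_{-\infty}^tu(s)\,e^{isH_*}e_0\,ds .
\end{equation}
By (\ref{sup}) and dominated convergence, this identity extends to bounded $\zeta$, and $u$ decays exponentially. Take $\zeta(x)=e^{ip\cdot x}v$ and $t=l\tau$. We obtain
$$
\langle v_{\sigma'}(p'),\widehat K(p',p)v\rangle=-i\,\langle v_{\sigma'}(p'),e\rangle\,\hat u(E_{\sigma'}(p')),
\qquad\hat u(E)=\int u(s)e^{isE}ds .
$$
The function $\hat u$ is analytic on $\R$, and $E_{\sigma'}$ is analytic and not constant. By Lemma \ref{bands}, it is enough to show that $u$ is not zero almost everywhere.

If it were, (\ref{duh}) would give $\zeta(t)=e^{-itH_*}\zeta$. Since $\beta\neq0$ on $[0,\tau)$, the function
$$
\langle e_0,\zeta(t)\rangle=\sum_\sigma e^{-itE_\sigma(p)}\langle e,v_\sigma(p)\rangle\langle v_\sigma(p),v\rangle
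$$
would vanish on that interval. The two frequencies are distinct, so Lemma \ref{bands} would force $v=0$.
\end{proof}

Let $K_z$ be the translate of $K$ by $z$. The operator $G=\sum_zK_z^*K_z$ is short range and translation invariant. Its symbol satisfies $\langle v,\hat G(p)v\rangle=\|K\zeta\|^2$ for $\zeta(x)=e^{ip\cdot x}v$. By Lemma \ref{scat} and compactness of $\T^d$,
\begin{equation}\label{Gpos}
G\ge C^{-1}.
\end{equation}

\subsection{Covariant matrices and the transfer operator}

Let $(\sh_z\theta)_x=\theta_{x+z}$. For $k\in\T^d$, a random matrix $R$ is {\bf $k$-covariant} if
$$
R(\theta)(x+z,y+z)=e^{ik\cdot z}R(\sh_z\theta)(x,y).
$$
We say covariant when $k=0$. The matrices $H$, $U$, $V$ are covariant. If $X=(X_1,\ldots,X_d)$ is the position operator, then $e^{ik\cdot X}$ is $k$-covariant.

\run{Function spaces}
We write $R_x$ for the row of index $x$. Let $\cH_k$ be the Hilbert space of $k$-covariant matrices with
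$$
\|R\|^2:=\E\sum_y|R(0,y)|^2=\E\sum_x|R(x,0)|^2<\infty .
$$
The two sums agree by translation invariance of $\mu$. The first shows that right multiplication by a short range covariant matrix $A$ has norm at most $\sup\|A\|_\op$. The second shows the same for left multiplication. If $A$ is unitary, both are isometries. We use the same norm, with the same properties, for matrices that depend on other independent and identically distributed site variables, such as $(w,\eta)$.

Let $\partial_z$ be the weak derivative in $\theta_z\in(0,1)$, and let $\|\cdot\|_\HS$ be the Hilbert--Schmidt norm of a whole matrix. By covariance,
$$
\|\nabla R\|^2:=\sum_z\E\|\partial_zR_0\|^2=\E\|\partial_0R\|_\HS^2 .
$$
We denote by $\cB_k$ the Banach space with norm $\|R\|+\|\nabla R\|$. On $\cH_0$ we put $\tr R=\frac12\E\Tr R(0,0)$. This is proportional to the scalar product with the identity, so it is invariant under conjugation by covariant unitaries.

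\run{The transfer operator}
We define
$$
\cL R(\eta)=\E\big[\,U(\theta)R(\theta)U(\theta)^*\ \big|\ T\theta=\eta\,\big].
$$
It is a contraction of $\cH_k$, it fixes the identity and it preserves $\tr$. The loss of norm is the variance of a martingale increment:
\begin{equation}\label{incr}
\|R\|^2-\|\cL R\|^2=\|URU^*-(\cL R)\circ T\|^2 .
\end{equation}

\begin{lemma}\label{LY}
For $R\in\cB_k$ we have $\|\nabla\cL R\|\le\lambda\|\nabla R\|+C\|R\|$. The operators $\cL_k=e^{-ik\cdot X}\cL\,e^{ik\cdot X}$ on $\cB_0$, where the exponentials act by left multiplication, depend analytically on $k$.
\end{lemma}

\begin{proof}
Let $F=URU^*$. Duhamel's formula gives
$$
\partial_0F=U(\partial_0R)U^*-ib'(\theta_0)\int_0^\tau e^{-isH}\big[B_0,e^{isH}Fe^{-isH}\big]e^{isH}ds .
$$
For any $F'\in\cH_k$, the commutator $[B_0,F']$ involves one row and one column, so $\E\|[B_0,F']\|_\HS^2\le4\|F'\|^2$. Hence $\|\nabla F\|\le\|\nabla R\|+C\|R\|$.

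Given $T\theta=\eta$, write $\theta_z=h_{a_z}(\eta_z)$ and $\mathsf s_z=(\log p_{a_z})'(\eta_z)$. Then
$$
\partial_z(\cL R)_0=\E[h'_{a_z}(\eta_z)\,\partial_zF_0\mid\eta]+\E[\mathsf s_zF_0\mid\eta].
$$
The first term contributes at most $\lambda\|\nabla F\|$. Given $\eta$, the variables $\mathsf s_z$ are independent, bounded and centred, since $\sum_ap_a'=0$. Bessel's inequality therefore gives $\sum_z\E\|\E[\mathsf s_zF_0\mid\eta]\|^2\le C\|F\|^2$. This proves the inequality. It also shows that the conditional expectation is bounded on $\cB_0$.

Finally $\cL_kR=\E[e^{-i\tau H^k}RU^*\mid T\theta]$ with $H^k=e^{-ik\cdot X}He^{ik\cdot X}$. Left multiplication by $H^k$ is bounded on $\cB_0$, because $\partial_0H^k=b'(\theta_0)B_0$. It is analytic in $k$ because the kernel of $H_0$ decays exponentially. Right multiplication by $U^*$ is bounded for the same reason.
\end{proof}

The main step of the paper is the following.

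\begin{proposition}\label{gap}
{\rm(a)} The spectral radius of $\cL$ is smaller than one on $\cB_k$ for $k\neq0$, and on $\{R\in\cB_0:\tr R=0\}$.

{\rm(b)} There is no $\chi\in\cB_0$ such that $U(X_1+\chi)U^*=X_1+\chi\circ T$.
\end{proposition}

\section{Proof of the spectral gap}\label{gapproof}

{\bf Almost invariant matrices}.
We argue by contradiction. By Lemma \ref{LY} the powers of $\cL$ are bounded on $\cB_k$. If (a) fails, the boundary of the spectrum contains a point $e^{i\alpha}$, which is then an approximate eigenvalue. So there are $R^j$ of norm one in $\cB_k$, with $\tr R^j=0$ if $k=0$, such that $\cL R^j-e^{i\alpha}R^j\to0$ in $\cB_k$. Lemma \ref{LY} shows that $\liminf\|R^j\|>0$. Put $Y^j=R^j$. By (\ref{incr}),
\begin{equation}\label{almost}
\|UY^jU^*-e^{i\alpha}\,Y^j\circ T\|\longrightarrow0 .
\end{equation}
If (b) fails, then (\ref{almost}) holds with $k=0$, $\alpha=0$, $R^j=\chi$ and $Y^j=X_1+\chi$. We treat both cases together, writing $Y^j=cX_1+R^j$ with $c\in\{0,1\}$.

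We call a sequence of random matrices $N^j$ {\bf negligible} if its rows satisfy $\|N^j_x\|_{L^2}\le C(1+|x|)$ and $\|N_x^j\|_{L^2}\to0$ for each $x$. We write $\approx$ for equality up to a negligible sequence. Negligibility is preserved by left multiplication by short range random matrices, by right multiplication by uniformly bounded random operators, and by a change of law with bounded density. The rows of $Y^j$ are bounded in $L^2$ by $C(1+|x|)$.

\run{Invariance under holonomies}
We claim that there are matrices $Z^j(w)$, depending only on the past, with
\begin{equation}\label{past}
V_w(\eta)^*\,Y^j(\eta)\,V_w(\eta)\approx Z^j(w).
\end{equation}
Let $\eta'$ be a copy of $\eta$ which is conditionally independent of it given $w$. Fix $n$. Iterating (\ref{almost}) shows that
$$
e^{in\alpha}\,V_w^n(\eta)^*Y^j(\eta)V_w^n(\eta)-\Pi_n(w,0)\,Y^j(\eta^{-n})\,\Pi_n(w,0)^*
$$
tends to zero in norm, and the same holds with $\eta'$. Given $w$, the coordinates of $\eta$ are independent, with densities bounded above and below by Lemma \ref{chain}(i). The Efron--Stein inequality and the Poincar\'e inequality on $[0,1]$ give
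$$
\|Y^j(\eta^{-n})-Y^j(\eta'^{-n})\|=\|R^j(\eta^{-n})-R^j(\eta'^{-n})\|\le C\lambda^n\|\nabla R^j\|.
$$
Replacing $V^n_w$ by $V_w$ produces an error $C\gamma^n$, uniformly in $j$, by Lemma \ref{holo}. Letting $j\to\infty$ and then $n\to\infty$, we find that the left side of (\ref{past}) and its version with $\eta'$ differ by a term whose norm tends to zero. So (\ref{past}) holds with $Z^j$ the conditional expectation of the left side given $w$.

\run{Passing to the null past}
Put $\widetilde Y^j=V^*Y^jV$. We claim that for every finite $\Lambda\subset\Z^d$,
\begin{equation}\label{finite}
\widetilde Y^j(\eta)\approx\E\big[\widetilde Y^j\ \big|\ \eta_{\Lambda^c}\big].
\end{equation}
Let now $\eta'$ be obtained from $\eta$ by resampling the coordinates in $\Lambda$ with law $m$, independently of $(w,\eta)$. By Lemma \ref{chain}(i), the law of $(w,\eta')$ has a bounded density with respect to that of $(w,\eta)$. Applying (\ref{past}) to both pairs, we get
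\begin{equation}\label{W}
W_wY^j(\eta)W_w^*\approx Y^j(\eta'),\qquad W_w=V_w(\eta')V_w(\eta)^* .
\end{equation}
The family $W_w-1$ is local. Given $\epsilon>0$, (\ref{unif}) provides a cylinder $O$ containing the null past such that
$$
\sum_{x,y}(1+|y|)\sup_{w\in O,\,\eta,\,\eta'}|(W_w-W_0)(x,y)|\le\epsilon .
$$
The conditional probability of $O$ given $(\eta,\eta')$ is bounded below. Multiply the law by the indicator of $O$ divided by this probability. This is a change of law with bounded density, and it leaves the law of $(\eta,\eta')$ unchanged. Under the new law, replacing $W_w$ by $W_0$ in (\ref{W}) changes the row $x$ by at most $C\epsilon(1+|x|)$ in $L^2$. Since $\epsilon$ is arbitrary, (\ref{W}) holds for $w=0$. This says that $\widetilde Y^j(\eta)\approx\widetilde Y^j(\eta')$, and (\ref{finite}) follows.

\run{The entries become deterministic}
Fix $x,y$ and $\epsilon>0$. By (\ref{past}) we have $\widetilde Y^j\approx LZ^j(w)L^*$, where $L=V(\eta)^*V_w(\eta)$ is short range with continuous entries. Apply the row version of (\ref{unif}) to the rows $x$ and $y$ of $L$. If $\Lambda$ is large, setting $\eta$ to zero outside $\Lambda$ in $L$ changes the entry $(x,y)$ of $LZ^jL^*$ by at most $\epsilon$ in $L^2$, for all $j$. So $\widetilde Y^j(x,y)$ is within $\epsilon+o(1)$ of a function of $(w,\eta_\Lambda)$.

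Now take conditional expectations given $(w_{\Lambda^c},\eta_{\Lambda^c})$. The sites are independent, so that function becomes a function of $w$ alone. By (\ref{finite}), $\widetilde Y^j(x,y)$ changes by $o(1)$. Lemma \ref{chain}(ii) gives $\limsup_j\var\widetilde Y^j(x,y)\le C\epsilon^2$, with $C$ independent of $\Lambda$. Hence these variances tend to zero.

Along a subsequence, every entry of $\widetilde Y^j$ therefore converges in $L^2$ to the corresponding entry of a deterministic matrix $Y=cX_1+r$. By Fatou's lemma $r\in\cH_k$.

\run{Identification of the limit}
By (\ref{almost}), for each $n$,
\begin{equation}\label{dyn}
\widetilde U_n(w,\eta)\,\widetilde Y^j(\eta^{-n})\,\widetilde U_n(w,\eta)^*\approx e^{in\alpha}\,\widetilde Y^j(\eta).
\end{equation}
Passing to the limit in each entry gives $\widetilde U_nY\widetilde U_n^*=e^{in\alpha}Y$ almost surely. By continuity and full support, this holds for every $(w,\eta)$. The choices $(0,0)$ and $(w_*,0)$ yield
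\begin{equation}\label{rel}
U_*YU_*^{-1}=e^{i\alpha}Y,\qquad KY=YK .
\end{equation}
Let $\hat r$ be the symbol of the translation invariant matrix $e^{-ik\cdot X}r$. It is square integrable.

In case (b), the first relation in (\ref{rel}) reads $i\partial_{p_1}\hat U_*+[\hat r,\hat U_*]=0$. Its diagonal element in $v_\sigma(p)$ gives $\partial_{p_1}E_\sigma=0$, which contradicts Lemma \ref{bands}. This proves (b).

From now on $c=0$. The first relation shows that $\langle v_{\sigma'}(p+k),\hat r(p)v_\sigma(p)\rangle$ vanishes almost everywhere outside the set where
$$
\tau\big(E_\sigma(p)-E_{\sigma'}(p+k)\big)\in\alpha+2\pi\Z .
$$
By Lemma \ref{bands} this set is null unless $k=0$ and $\sigma=\sigma'$. So $r=0$ if $k\ne0$. If $k=0$, then $\hat r(p)$ is diagonal in the basis $v_\pm(p)$, with eigenvalues $r_\pm(p)$. The second relation in (\ref{rel}) becomes
$$
\big(r_{\sigma'}(p')-r_\sigma(p)\big)\,\langle v_{\sigma'}(p'),\widehat K(p',p)v_\sigma(p)\rangle=0
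$$
for almost every $(p',p)$. By Lemma \ref{scat}, $r$ is a multiple of the identity. Since $\tr r=\lim\tr R^j=0$, again $r=0$. In all cases,
\begin{equation}\label{entries}
\widetilde Y^j(x,y)\to0\ \text{ in }L^2\text{ for all }x,y .
\end{equation}

\run{No escape from the diagonal}
It remains to exclude that the norm of $\widetilde Y^j$ is carried by entries far from the diagonal. We first show that
\begin{equation}\label{comm}
[K,\widetilde Y^j]\approx0 .
\end{equation}
Only the first $l$ letters of the pasts matter here. Starting from the random pair $(w,\eta)$, replace the letters at the origin by $(a_1,\ldots,a_l)$ to get $w'$, and by $(0,\ldots,0)$ to get $w''$. Let $\theta',\theta''$ be the corresponding configurations $\eta^{-l}$. Both $(w',\eta)$ and $(w'',\eta)$ have bounded densities with respect to $(w,\eta)$. So (\ref{dyn}) gives
$$
S'\,\widetilde Y^j(\theta')\,S'^*\approx\widetilde Y^j(\theta''),\qquad
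S'=\widetilde U_l(w'',\eta)^*\,\widetilde U_l(w',\eta).
$$
By Lemma \ref{holo} the family $S'-1$ is local, and $S'=S$ at $(w,\eta)=(0,0)$. Given $\epsilon>0$, (\ref{unif}) provides a finite $\Lambda\ni0$ and an event $O$ of positive probability, depending only on the variables in $\Lambda$, with $\sum_{x,y}\sup_O|(S'-S)(x,y)|\le\epsilon$.

Let $\bar Y^j$ be the right side of (\ref{finite}), evaluated at $\theta'_{\Lambda^c}=\theta''_{\Lambda^c}$. Then $\widetilde Y^j(\theta')\approx\bar Y^j\approx\widetilde Y^j(\theta'')$, so that $[S',\bar Y^j]\approx0$. The event $O$ is independent of $\bar Y^j$. Conditioning on it, we get $\limsup_j\|[S,\bar Y^j]_x\|_{L^2}\le C\epsilon$ for each $x$. By (\ref{finite}) the same bound holds for $\widetilde Y^j$, and (\ref{comm}) follows.

By covariance, (\ref{comm}) holds for every $K_z$. Now write
$$
G\,\widetilde Y^j=\sum_zK_z^*\,[K_z,\widetilde Y^j]+\sum_zK_z^*\,\widetilde Y^jK_z .
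$$
Since $K$ is local, dominated convergence applies to the row $0$ of each sum. That row tends to zero in $L^2$, by (\ref{comm}) for the first sum and by (\ref{entries}) for the second. Thus $\|G\widetilde Y^j\|\to0$. By (\ref{Gpos}), $\|R^j\|=\|\widetilde Y^j\|\to0$, which is a contradiction. Proposition \ref{gap} is proved. \qed

\section{Proof of the main theorems}\label{proofs}

{\bf The diffusion constant}.
By Proposition \ref{gap}(a), $1$ is a simple isolated eigenvalue of $\cL_0$, and the rest of the spectrum lies in a smaller disk. By Lemma \ref{LY} and analytic perturbation theory \cite[Ch.~VII]{Ka}, there is $k_0>0$ such that
\begin{equation}\label{pert}
\cL_k^nR=\nu_k^n\,\ell_k(R)\,\Phi_k+O(\gamma^n\|R\|_{\cB_0})\qquad(|k|\le k_0).
\end{equation}
The eigenvalue $\nu_k$, the linear form $\ell_k$ and the eigenvector $\Phi_k$ are analytic in $k$, with $\nu_0=1$, $\ell_0=\tr$, $\Phi_0=1$ and $\tr\Phi_k=1$. The estimate also holds for small complex $k$. For real $k$ outside any fixed neighbourhood of $0$ in $\T^d$, Proposition \ref{gap}(a) and compactness give $\|\cL_k^n\|_{\cB_0}\le C\gamma^n$. Decreasing $k_0$ if necessary, we also have $|\nu_k|\ge\gamma^{1/2}$ in (\ref{pert}).

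We have
$$
\tr\cL_k^n1=\sum_ye^{ik\cdot y}P_n(y),\qquad P_n(y)=\tfrac12\,\E|U_n(0,y)|^2 .
$$
The probability $P_n$ is invariant under reflections and permutations of the coordinates, and hence so is $\nu_k$. Therefore, for some real $D$,
$$
\nu_k=1-D\tau|k|^2+O(|k|^3),\qquad\sum_yy_1^2P_n(y)=2D\tau n+O(1).
$$

To see that $D>0$, let $I=UX_1U^*-X_1$ and $\bar I=\E[I\mid T\theta]$. Then $i\bar I$ is the derivative of $\cL_k1$ in $k_1$ at $0$. So $\bar I\in\cB_0$, and $\tr\bar I=0$ by symmetry. The series $\chi=\sum_{n\ge0}\cL^n\bar I$ converges in $\cB_0$, and
$$
\Xi=U(X_1+\chi)U^*-X_1-\chi\circ T
$$
satisfies $\E[\Xi\mid T\theta]=0$. The matrix $U_n(X_1+\chi)U_n^*-X_1-\chi\circ T^n$ is the sum over $j<n$ of the matrices $\Xi\circ T^j$, each conjugated by the unitary $U_{n-j-1}\circ T^{j+1}$. These terms are reverse martingale increments, so the squared norm of the sum is $n\|\Xi\|^2$. On the other hand $\|U_nX_1U_n^*-X_1\|^2=2\sum_yy_1^2P_n(y)$. We conclude that
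\begin{equation}\label{GK}
D=\frac{\|\Xi\|^2}{4\tau},
\end{equation}
which is positive by Proposition \ref{gap}(b). We may thus assume that $|\nu_k|\le e^{-\kappa|k|^2}$ for real $k$ with $|k|\le k_0$.

\run{The averaged state}
Let $\psi$ be a unit vector. The estimates we are going to prove pass to limits in $\ell^2$, so we may assume that $\psi$ has finite support. Put $\Theta_j=T^j\theta$ and
$$
\rho_j(\Theta_j)=\E[\psi_j\psi_j^*\mid\Theta_j],\qquad\text{that is,}\qquad\rho_j=\cL^j(\psi\psi^*).
$$
The Bloch transform of a random Hilbert--Schmidt matrix $R$ is the $k$-covariant matrix
$$
R^{(k)}(\theta)(x,y)=\sum_ze^{-ik\cdot z}R(\sh_{-z}\theta)(x+z,y+z).
$$
It commutes with multiplication by covariant matrices and with $\cL$. Moreover $\E\|R\|_\HS^2=\int\|R^{(k)}\|^2dk$, where $dk$ is the normalized Haar measure. Thus $\rho_j^{(k)}=e^{ik\cdot X}\cL_k^jr_k$, where $r_k$ is the deterministic translation invariant matrix with
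$$
r_k(0,y)=\sum_ze^{-ik\cdot z}\psi(z)\psi(z+y)^* .
$$
We have
\begin{equation}\label{rk}
|r_k(0,y)|\le1,\qquad\int|r_k(0,y)|^2dk\le\|\psi\|_\infty^2,\qquad\int\|r_k\|^2dk=1 .
\end{equation}

On deterministic matrices $r$, the linear forms $\tr\cL_k^nr$ and $\ell_k(r)$ are given by pairing the row $r(0,\cdot)$ with kernels, say $a_{n,k}(y)$ and $l_k(y)$. By (\ref{pert}) and (\ref{cone}),
$$
|a_{n,k}(y)-\nu_k^nl_k(y)|\le C\gamma^n,\qquad|a_{n,k}(y)|\le Ce^{Cn-\kappa|y|}.
$$
Taking for $n$ a small multiple of $|y|$ shows that $|l_k(y)|\le Ce^{-\kappa|y|}$, uniformly for $|k|\le k_0$. Interpolating between these bounds, and using $|l_k(y)-l_0(y)|\le C|k|$, we get
$$
\sum_y|a_{n,k}(y)-\nu_k^nl_k(y)|\le C\gamma^n,\qquad\sum_y|l_k(y)-l_0(y)|\le C|k|^{1/2}.
$$
Since $2\tr\cL_k^nr_k=\E\langle\psi_n,e^{-ik\cdot X}\psi_n\rangle$, the first bound in (\ref{rk}) gives
\begin{equation}\label{mean}
\big|\E\langle\psi_n,e^{-ik\cdot X}\psi_n\rangle-\nu_k^n\langle\psi,e^{-ik\cdot X}\psi\rangle\big|\le C(|k|^{1/2}+\gamma^n).
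\end{equation}
The second bound in (\ref{rk}) and Minkowski's inequality give
\begin{equation}\label{slow}
\int_{|k|\le k_0}|\ell_k(r_k)|^2dk\le C\|\psi\|_\infty^2 .
\end{equation}

\run{Martingale procedure}
We turn to Theorem \ref{devroye} and assume $\|A\|_\op=1$. Put $M=\langle\psi_n,A\psi_n\rangle$ and $M_j=\E[M\mid\Theta_j]$. For an integer $L$ with $1\le L<n$,
\begin{equation}\label{mart}
\var M=\E\var(M\mid\Theta_L)+\sum_{j=L}^{n-2}\E\var(M_j\mid\Theta_{j+1})+\var M_{n-1}.
\end{equation}
Let $\rho_j^+=U\rho_jU^*$. For $j<n$ we have $M_j=\Tr\big(A_{j+1}\,\rho_j^+(\Theta_j)\big)$, where $A_{j+1}$ has norm one, depends only on $\Theta_{j+1}$, and $A_n=A$. The coordinates of $\Theta_j$ are independent, and they remain so given $\Theta_{j+1}$. By the Efron--Stein inequality, we must therefore control in the trace norm $\|\cdot\|_1$ how $\rho_j^+$ depends on one site.

\run{Regularity estimates}
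The part of the Lipschitz constants of \cite{CCS} is played by
$$
\Gamma_{i,z}(\eta)^2=\int_0^\tau\big\|\big[B_z,e^{-isH(\eta)}\rho_i(\eta)e^{isH(\eta)}\big]\big\|_\HS^2\,ds,
\qquad g_i^2=\sum_z\E\,\Gamma_{i,z}^2 .
$$

\begin{lemma}\label{onesite}
If $\eta$ and $\eta'$ differ only at $z$, then
$$
\|\rho_j^+(\eta)-\rho_j^+(\eta')\|_1^2\le C\sum_{i=0}^j\gamma^{j-i}\,\E\big[\Gamma_{i,z}(\Theta_i)^2\mid\Theta_j=\eta\big].
$$
\end{lemma}

\begin{proof}
Run backward chains $(\Theta_i)_{i\le j}$ and $(\Theta'_i)_{i\le j}$ from $\eta$ and $\eta'$. Use the same branches away from $z$, and the coupling of Lemma \ref{chain}(iii) at $z$. Then $\rho_j^+(\eta)-\rho_j^+(\eta')$ is the expectation of the difference of the two states $\psi_{j+1}\psi_{j+1}^*$. By telescoping, this difference is the sum over $i\le j$ of
$$
U(\Theta_i)\,\psi_i\psi_i^*\,U(\Theta_i)^*-U(\Theta'_i)\,\psi_i\psi_i^*\,U(\Theta'_i)^*,
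$$
conjugated by $U(\Theta_j')\cdots U(\Theta'_{i+1})$, where $\psi_i$ is evolved with the first chain.

In the $i$-th term, condition on both chains at the times $i,\ldots,j$. Since the coupling is made step by step, $\psi_i\psi_i^*$ is replaced by $\rho_i(\Theta_i)$. A commutator with $B_z$ has rank at most two, so its trace norm is at most $\sqrt2$ times its Hilbert--Schmidt norm. By Duhamel's formula, the trace norm of the conditioned term is at most
$$
C\,|(\Theta_i)_z-(\Theta'_i)_z|\ \Gamma_{i,z}(\Theta_i).
$$
We conclude by Lemma \ref{chain}(iii) and the Cauchy--Schwarz inequality, applied to the expectation and then to the sum over $i$.
\end{proof}

\begin{lemma}\label{gi}
We have $g_i^2\le C\gamma^i+\epsilon_i$, where $\epsilon_i\ge0$ and $\sum_i\epsilon_i\le C\|\psi\|_\infty^2$.
\end{lemma}

\begin{proof}
A scalar function $a(X)$ commutes with every $B_z$. Hence, for any Hilbert--Schmidt matrix $R$,
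$$
\sum_z\|[B_z,R]\|_\HS^2\le4\|R-a(X)\|_\HS^2 .
$$
Choose $a$ with $\hat a(k)=\nu_k^i\,\ell_k(r_k)$ for $|k|\le k_0$ and $\hat a(k)=0$ otherwise. The Bloch transform of $a(X)$ is $\hat a(k)e^{ik\cdot X}$. We have $\|\Phi_k-1\|\le C|k|$, and for $s\le\tau$,
$$
\|e^{-isH}e^{ik\cdot X}e^{isH}-e^{ik\cdot X}\|\le C|k| .
$$
The Plancherel formula, (\ref{pert}) and the decay of $\cL_k^i$ for $|k|>k_0$ now give
$$
g_i^2\le C\gamma^i\int\|r_k\|^2dk+C\int_{|k|\le k_0}|k|^2e^{-2\kappa|k|^2i}\,|\ell_k(r_k)|^2dk .
$$
The first integral equals one. Since $\sum_i|k|^2e^{-2\kappa|k|^2i}\le C$, the sum over $i$ of the second is controlled by (\ref{slow}).
\end{proof}

\begin{lemma}\label{early}
We have $\E\var(M\mid\Theta_L)\le CL^{d+4}\|\psi\|_\infty^2$ if $n>L$. The same bound holds for $\var M$ if $n\le L$.
\end{lemma}

\begin{proof}
Given $\Theta_L$, we have $M=\langle\psi_L,A_L\psi_L\rangle$ with $A_L$ fixed of norm one, and the coordinates of $\theta$ are independent. Resample the coordinate $z$. This changes the field only at $z$. Let $\psi(s)$ and $\psi'(s)$ be the old and new solutions, $\cU$ the old propagator, and $\delta=\psi'_L-\psi_L$. By (\ref{sup}), $\|\psi'(s)\|_\infty\le\Lambda_L:=CL^{d/2}\|\psi\|_\infty$ for $s\le L\tau$. The two forms of Duhamel's formula give, for any vector $\zeta$,
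$$
|\langle\delta,\zeta\rangle|\le C\Lambda_L\int_0^{L\tau}|(\cU(s,L\tau)\zeta)(z)|\,ds,
$$
$$
\|\delta\|\le C\Lambda_LL,\qquad\|\delta\|\le C\int_0^{L\tau}|\psi(s)(z)|\,ds .
$$
The change of $M$ is at most $|\langle\delta,A_L\psi_L\rangle|+|\langle\delta,A_L^*\psi_L\rangle|+\|\delta\|^2$. The vectors $A_L\psi_L$ and $A_L^*\psi_L$ do not depend on $z$, and $\cU$ is unitary. So the sum over $z$ of the squared changes is at most $C\Lambda_L^2L^4$, and the Efron--Stein inequality concludes. If $n\le L$, argue in the same way at time $n$, without conditioning.
\end{proof}

\noindent{\bf Final estimates}.
By the Efron--Stein inequality and Lemmas \ref{onesite} and \ref{gi}, the last two terms of (\ref{mart}) add up to at most
$$
C\sum_{j\ge L}\sum_{i=0}^j\gamma^{j-i}g_i^2\le C\big(L\gamma^L+\|\psi\|_\infty^2\big).
$$
Take for $L$ a large multiple of $1+|\log\|\psi\|_\infty|$ and use Lemma \ref{early}. This proves Theorem \ref{devroye}.

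\medskip

We finally prove Theorem \ref{heat}. By linearity we may normalize the initial data so that $\|\psi\|=1$, that is, $\cE=1/2$. Let $g$ be bounded and Lipschitz, and put $g_N=g(X/N)$. The commutators of $g_N$ with $\omega$, $\Delta$ and $H$ have norm $O(1/N)$, and $\|q\|\le\omega_0^{-1}$. Comparing $\cE_x$ with $\frac12|\psi(x)|^2$, and moving the time by less than $\tau$, we obtain
$$
\int g\,d\pi^N_t=\langle\psi_n,g_N\psi_n\rangle+O(1/N),\qquad n=\lfloor N^2t/\tau\rfloor,
$$
uniformly in $\theta$. Take $g(x)=e^{-i\xi\cdot x}$ and $k=\xi/N$. Then $\nu_k^n\to e^{-Dt|\xi|^2}$, and (\ref{mean}) shows that the Fourier transform of $\E\pi^N_t$ converges to that of $\pi_t$. By L\'evy's theorem, $\E\pi_t^N$ converges weakly to $\pi_t$, which is the first assertion.

The kernel of $\omega$ is summable, so $\|\psi\|_\infty^2\le C\max_x\cE_x(0)/\cE$. If this tends to zero, Theorem \ref{devroye} with $A=g_N$ shows that the variance of $\int g\,d\pi_t^N$ tends to zero. This gives the second assertion. \qed

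\end{document}
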